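\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb,geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conjecture}[thm]{Conjecture}
\newcommand{\tbb}{\overline{tb}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title{Legendrian large cables and the contact width of a knot}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a knot type has Legendrian large cables if and only if it is smoothly slice and its contact width is at least $-1/3$, and we compute from the width which cables are large and by how much. We prove that the width of a nontrivial knot is attained by a solid torus. It follows that the width is rational and that only finitely many cables are large, which answers a question of Yasui. We then show that every rational number is the width of a knot that is not slice, and that every rational number in $[-1,0]$ is the width of a Lagrangian slice knot. This disproves a conjecture of Etnyre, Li and Tosun.
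\end{abstract}

\maketitle

\section{Introduction}

Etnyre and Honda \cite{EH} associated to each knot type $K$ in $(S^3,\xi_{std})$ its \emph{contact width} $w(K)$, the supremum of the dividing slopes of the solid tori with convex boundary that represent $K$. It lies between the maximal Thurston--Bennequin invariant $\tbb(K)$ and $\tbb(K)+1$. They called $K$ \emph{uniformly thick} if every such solid torus thickens to a standard neighborhood of a Legendrian representative with maximal invariant. The cables of such a knot can be studied inside standard neighborhoods, and in particular a $(p,q)$-cable has $tb\le pq$. Yasui \cite{Y} found ribbon knots for which this inequality fails. In this paper we determine exactly when it fails, and we determine the possible values of the width.

A curve in the class $p\lambda+q\mu$, where $\lambda$ is the Seifert longitude and $\mu$ the meridian, has slope $q/p$. We write $K_{p,q}$ for the corresponding cable and always take $p\ge2$. A knot type is \emph{slice} if it is smoothly slice, and \emph{Lagrangian slice} if some Legendrian representative bounds a Lagrangian disk in the standard $B^4$.

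\subsection{Knots with Legendrian large cables}

Following McCullough \cite{M}, we call $K_{p,q}$ \emph{Legendrian large} if $\tbb(K_{p,q})>pq$, and we say that $K$ has \emph{Legendrian large cables} if some $K_{p,q}$ is large. His main theorem is the following.

\begin{thm}[McCullough, {\cite[Theorem 1.3]{M}}]\label{thm:M}
If $K$ has Legendrian large cables, then $K$ is represented by a virtually overtwisted solid torus. This torus does not thicken to a standard neighborhood of a Legendrian knot, so $K$ is not uniformly thick.
\end{thm}

Chakraborty, Etnyre and Min \cite{CEM} identified the thickened tori that contain large cables. Building on this, Etnyre, Li and Tosun proved the strongest previous result.

\begin{thm}[Etnyre--Li--Tosun, {\cite[Theorems 1.4 and 1.9]{ELT}}]\label{thm:ELT}
\leavevmode
\begin{enumerate}
\item If $\tbb(K_{p,q})=pq+k$ with $k>0$, then $K$ is Lagrangian slice, $(p,q)=(n,-1)$ for some $n$, and $w(K)\ge -1/(n+k)$.
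\item If a solid torus representing $K$ has two dividing curves and is virtually overtwisted, then $K$ is Lagrangian slice and the dividing slope lies in $(-1/2,0)$.
\end{enumerate}
\end{thm}

These are necessary conditions. Our main theorem gives conditions that are both necessary and sufficient, and lists all the large cables.

\begin{thm}\label{thm:main}
Let $K$ be a knot type in $S^3$.
\begin{enumerate}
\item $K$ has Legendrian large cables if and only if $K$ is slice and $w(K)\ge-1/3$.
\item $K$ is represented by a virtually overtwisted solid torus if and only if $K$ is slice and $w(K)>-1/2$.
\item Suppose that $K$ is nontrivial and slice, with $\tbb(K)=-1$. Then $w(K)<0$. If we set $d(K)=\lfloor -1/w(K)\rfloor$, then
\[
\tbb(K_{n,-1})=\min\{-1,\ d(K)-2n\}\qquad\text{for all } n\ge2 .
\]
The Legendrian large cables of $K$ are exactly the $K_{n,-1}$ with $2\le n<d(K)$.
\end{enumerate}
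\end{thm}

Yasui asked whether a knot with $\tbb(K_{n,-1})=-1$ for all $n$ must be trivial \cite[Question 4.6]{Y}. The answer is yes, in a stronger form.

\begin{cor}\label{cor:yasui}
The unknot is the only knot type with infinitely many Legendrian large cables.
\end{cor}

\subsection{The values of the contact width}

Theorem~\ref{thm:main} reduces the study of large cables to the study of the width. The expected behavior of the width was as follows.

\begin{conjecture}[Etnyre--Li--Tosun, {\cite[Conjecture 1.5]{ELT}}]\label{conj}
Let $K$ be a nontrivial knot type. If $K$ is not Lagrangian slice, then $w(K)=\tbb(K)$. If $K$ is Lagrangian slice, then $\tbb(K)<w(K)<\tbb(K)+1$.
\end{conjecture}

The same authors point out that it was not known whether the supremum defining $w(K)$ is attained. Call a solid torus \emph{non-thickenable} if it has no thickening of larger slope.

\begin{thm}\label{thm:attained}
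Let $K$ be a nontrivial knot type. Every solid torus representing $K$ thickens to a non-thickenable one, and the slopes of the non-thickenable ones contain no infinite strictly increasing sequence. The width $w(K)$ is the slope of a solid torus representing $K$. In particular, $w(K)$ is rational and $w(K)<\tbb(K)+1$.
\end{thm}

Thus the upper bound in Conjecture~\ref{conj} holds. Its other two assertions are false, and in fact there is no further restriction on the value of the width.

\begin{thm}\label{thm:realize}
Every rational number is the contact width of a knot that is not slice. Every rational number in $[-1,0]$ is the contact width of a Lagrangian slice knot.
\end{thm}

A knot that is not slice and has width $1/2$ contradicts the first assertion of Conjecture~\ref{conj}. It also has a non-thickenable solid torus of slope greater than $\tbb$, which answers \cite[Question 1.13]{ELT}. A Lagrangian slice knot of width $-1$ contradicts the lower bound in the second assertion. Finally, a slice knot of width $-2/5$ has virtually overtwisted solid tori but no large cables, so the converse of Theorem~\ref{thm:M} is false.

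The proof of Theorem~\ref{thm:attained} adapts the normalization method of Colin, Giroux and Honda \cite{CGH} to a boundary whose dividing set varies. Its last step is a cancellation of boundary terms in the spirit of Hatcher \cite{Ha}. The knots in Theorem~\ref{thm:realize} are satellites whose companions are Yasui's ribbon knots. We do not compute the widths of Yasui's knots themselves, and we leave the following open.

\smallskip
\textbf{Question:} Is there a hyperbolic knot that is not slice and has $w(K)>\tbb(K)$?

\section{Background}

We use convex surface theory as developed in \cite{H1}. This includes Legendrian realization, edge rounding, the imbalance principle, and the formula $tw(c,\Sigma)=-\frac12|c\cap\Gamma_\Sigma|$ for a Legendrian curve $c$ on a convex surface $\Sigma$. Attaching a bypass along an arc of a curve $c$ lowers the intersection of the dividing set with $c$ by two, and changes nothing away from that arc. A trivial bypass always exists \cite{H2}.

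In a tight manifold, the Legendrian boundary of an oriented surface $\Sigma$ has total twisting at most $-\chi(\Sigma)$ \cite{El}. We refer to this as the Bennequin inequality. A Legendrian knot in a slice knot type satisfies $tb+|r|\le-1$ \cite{R}.

Solid tori in $(S^3,\xi_{std})$ are taken to have convex boundary, which can be arranged by a small perturbation. The \emph{slope} of a solid torus is its dividing slope, and a \emph{thickening} is a larger concentric solid torus. We write $r\cdot s$ for the geometric intersection number of two slopes.

\begin{thm}[Giroux, Honda, \cite{Gi,H1}]\label{thm:class}
Tight contact structures on a solid torus with two dividing curves of slope $s$ correspond to choices of sign on the edges, other than the first, of the shortest clockwise path from $\infty$ to $s$ in the Farey graph, up to shuffling within continued fraction blocks. The signed edges are basic slices. The structure is universally tight if and only if all the signs agree. The slopes of the concentric solid tori inside it are the rational numbers in $(-\infty,s]$, and each occurs with two dividing curves.
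\end{thm}

We record three standard consequences.
\begin{itemize}
\item A solid torus with two dividing curves of integer slope $t$ is a standard neighborhood of a Legendrian knot with $tb=t$.
\item For slope $-1/n$ the path is $\infty,-1,-1/2,\dots,-1/n$. The $n$ tight structures are the complements in $(S^3,\xi_{std})$ of standard neighborhoods of the $n$ Legendrian unknots with $tb=-n$.
\item A universally tight solid torus of slope $s$ contains a \emph{toric} solid torus with boundary slope any given real number less than $s$. By this we mean a rotationally invariant model in which the radial segments are Legendrian and the concentric tori have linear characteristic foliations of increasing slope.
\end{itemize}

The next lemma reduces the general case to that of two dividing curves. It comes from Honda's analysis of nonrotative layers \cite[Section 5]{H1}. A proof is also contained in that of \cite[Proposition 3.2]{M}, where this step does not use universal tightness.

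\begin{lem}\label{lem:two}
A tight solid torus $V$ with convex boundary contains a concentric solid torus $V^-$ with two dividing curves of the same slope, such that $V$ embeds concentrically in a copy $V^+$ of $V^-$, preserving slopes.
\end{lem}

In particular, Theorem~\ref{thm:ELT}(2) holds for any number of dividing curves. We will also need the following two results.

\begin{thm}[Chakraborty--Etnyre--Min, {\cite[Theorem 1.11]{CEM}}]\label{thm:CEM}
Let $k>0$. The cable $K_{p,q}$ has a Legendrian representative with $tb=pq+k$ if and only if the boundary of some solid torus representing $K$ has a collar that is a continued fraction block with $k$ positive and $k$ negative basic slices and middle slope $q/p$.
\end{thm}

\begin{thm}[Golla, {\cite[Theorem 1.1]{Go}}]\label{thm:golla}
Let $L\subset(S^3,\xi_{std})$ be a Legendrian knot of type $K$. If $tb(L)-r(L)=2\tau(K)-1$, $tb(L)+1\ge2\tau(K)$ and $\tau(K)=\nu(K)$, then contact $(+1)$-surgery on $L$ has nonzero Ozsv\'ath--Szab\'o contact invariant.
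\end{thm}

Suppose that $N\subset S^3$ has two dividing curves of slope $-1/n$. Let $Y(N)$ be the contact manifold obtained by replacing $N$ with a solid torus $S$ whose meridian has slope $0$. The dividing curves are longitudes of $S$, and we give $S$ its unique tight structure.

A convex torus is \emph{mixed} if it lies between two adjacent basic slices of opposite sign. The next statement is established in the proofs of \cite[Theorems 1.4 and 1.9]{ELT}. We recall the argument, since we need the statement in this form.

\begin{prop}[Etnyre--Li--Tosun]\label{prop:mixed}
If $N\subset(S^3,\xi_{std})$ has mixed boundary and its slope is not an integer, then the slope is $-1/n$ for some $n\ge2$, and $Y(N)$ has an exact symplectic filling.
\end{prop}

\begin{proof}
We apply the splitting theorem of Christian and Menke \cite[Theorem 1.1]{CM}. It gives a slope $e$, joined by a Farey edge to the slope of $N$, with the following property. Cut $S^3$ along $\partial N$ and fill both pieces with tight solid tori of meridian $e$. Then the resulting pair of manifolds has an exact filling $W$, and $B^4$ is obtained from $W$ by attaching a round $1$-handle.

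The cocore of the handle is a solid torus that separates $B^4$, so $W$ has two components. By the Mayer--Vietoris sequence one of them is a homology circle, so its boundary has infinite first homology. Hence $e=\infty$ or $e=0$. The slope of $N$ is not an integer, so $e=0$ and the slope is $\pm1/n$. If it were positive, $N$ would contain a Legendrian divide of slope $0$, and this would bound an overtwisted disk after filling.
\end{proof}

\section{Large Cables and Virtually Overtwisted Solid Tori}

In this section we prove Theorem~\ref{thm:main}. We assume Theorem~\ref{thm:attained}, whose proof in Section~\ref{sec:attained} is independent of this section. The point is that for a slice knot the signs in a solid torus may be chosen freely.

\begin{prop}\label{prop:signs}
Let $K$ be slice, and let $N\subset(S^3,\xi_{std})$ represent $K$ and have two dividing curves of slope $-1/n$. If the contact structure on $N$ is replaced by any tight structure with the same boundary, then the resulting structure on $S^3$ is isotopic to $\xi_{std}$. Moreover, $Y(N)$ is contact $(+1)$-surgery on any Legendrian core of $N$ with $tb=-1$.
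\end{prop}

We prove this at the end of the section, after using it.

\subsubsection*{Proof of Theorem~\ref{thm:main}}
We begin with (3). By Theorem~\ref{thm:attained} we have $-1\le w(K)<0$. Put $d=d(K)$. The same theorem shows that $K$ is represented by a solid torus of slope $-1/d$, and by definition all its solid tori have slope less than $-1/(d+1)$.

By Theorem~\ref{thm:ELT}(1), only the cables $K_{n,-1}$ can be large, and $\tbb(K_{n,-1})=-n+k$ with $k>0$ forces $n+k\le d$. It also forces $k\le n-1$, because $K_{n,-1}$ is slice.

Suppose that $2\le n<d$, and let $k=\min\{n-1,d-n\}$. By Proposition~\ref{prop:signs} there is a solid torus of slope $-1/(n+k)$ representing $K$ in which the block
\[
-\frac1{n-k},\ \dots,\ -\frac1n,\ \dots,\ -\frac1{n+k}
\]
has $k$ signs of each kind. Theorem~\ref{thm:CEM} gives a Legendrian cable with $tb=-n+k=\min\{-1,d-2n\}$, and we have just seen that this is maximal.

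Now suppose that $n\ge d$, so that $K_{n,-1}$ is not large. A ruling curve, or a Legendrian divide if $n=d$, on a torus with two dividing curves of slope $-1/d$ has $tb=-n-(n-d)$. This settles the case $n=d$. If $n>d$, any Legendrian representative has nonpositive twisting relative to the cabling torus. It therefore lies on the convex boundary of a solid torus representing $K$, of some slope $-a/b<-1/(d+1)$. Then $b\le(d+1)a-1$, so
\[
(-a/b)\cdot(-1/n)=an-b\ge a(n-d-1)+1\ge n-d .
\]
Hence $tb\le d-2n$, and (3) is proved.

The conditions in (1) and (2) are necessary by Theorem~\ref{thm:ELT}. Conversely, let $K$ be slice. If $w(K)\ge-1/3$, then some solid torus representing $K$ has slope $-1/3$. Here we use Theorem~\ref{thm:attained}, or $w=0$ if $K$ is trivial. Proposition~\ref{prop:signs} lets us make its two signs opposite, and Theorem~\ref{thm:CEM} shows that $K_{2,-1}$ is large.

If $w(K)>-1/2$, then some solid torus representing $K$ is the union of a solid torus of slope $-1/2$ and one further basic slice. By Proposition~\ref{prop:signs} we can give the edge from $-1$ to $-1/2$ the sign opposite to that slice. The result is virtually overtwisted. \qed

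\subsubsection*{Proof of Corollary~\ref{cor:yasui}}
A nontrivial knot with a large cable is slice and has $\tbb=-1$ by Theorem~\ref{thm:ELT}, so Theorem~\ref{thm:main}(3) applies. The $(n,-1)$-cable of the unknot is an unknot, and is large for all $n\ge2$. \qed

\subsubsection*{Proof of Proposition~\ref{prop:signs}}
Let $X$ be the exterior of $N$. Let $\eta$ be any tight structure on $N$ with the given boundary, and let $L_\eta$ be a Legendrian core of $(N,\eta)$ with twisting $-1$. Contact $(+1)$-surgery on $L_\eta$ turns $N$ into a solid torus whose meridian has slope $0$.

We claim that this solid torus is tight. Indeed, $(N,\eta)$ embeds in $(S^3,\xi_{std})$ as the complement of a Legendrian unknot. There $L_\eta$ is the unknot with $tb=-1$, on which contact $(+1)$-surgery gives the tight $S^1\times S^2$. So the surgered solid torus is the solid torus $S$ in the definition of $Y(N)$.

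Thus contact $(+1)$-surgery on $L_\eta\subset X\cup(N,\eta)$ gives $Y(N)$, whichever $\eta$ we started with. Equivalently, each $X\cup(N,\eta)$ is obtained by Legendrian surgery on a knot in $Y(N)$.

For the original structure, $L_\eta$ is a slice knot in $(S^3,\xi_{std})$ with $tb=-1$. So $r=0$ and $\tau=\nu=0$, and $Y(N)$ has nonzero contact invariant by Theorem~\ref{thm:golla}. Legendrian surgery preserves this property \cite{OS,LS}. Hence every $X\cup(N,\eta)$ is tight, and is isotopic to $\xi_{std}$ by \cite{El}. \qed

\section{Thickening Solid Tori}\label{sec:attained}

In this section $K$ is nontrivial, and we prove Theorem~\ref{thm:attained}. We first fix a smooth decomposition of the exterior of a tubular neighborhood $N_0$ of $K$.

Gathering the feet of a tunnel system gives a graph $G$ with one vertex, one arc from the vertex to $\partial N_0$, and some loops, such that the exterior $H$ of $Z=N_0\cup\nu(G)$ is a handlebody. The surface $F=\partial Z$ is the union of a once-punctured torus $T_0\subset\partial N_0$, a planar surface $F_*$ around the vertex, and annuli $A_j$ around the arcs of $G$. Choose disks $D_i$ that cut $H$ into a ball $B$, and let $C=\bigcup\partial D_i$.

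After pushing inessential arcs into $F_*$ and making finger moves, we may assume that $C$ meets each $A_j$ in a nonempty set of spanning arcs, and meets $T_0$ in essential arcs that fall into exactly three isotopy classes. We call these arcs of $C$ \emph{edges}. We view $\partial N_0$ as $\R^2/\Z^2$, punctured at a very small disk about the origin. Each edge in $T_0$ is then a straight segment running very close to one of three closed geodesics $g_1,g_2,g_3$ through the origin. The \emph{faces} are the disks $D_i$ and the disks into which the edges cut $T_0$ and the $A_j$.

For a solid torus $N$ representing $K$, let $\gamma(N)=(p,q)$ be the homology class of its whole dividing set, with the components oriented in parallel and $p>0$. Set
\[
\|N\|=\sum_{i=1}^3|\det(g_i,\gamma(N))| .
\]
Call $N$ \emph{minimal} if no thickening of $N$ has smaller norm. Every solid torus has a minimal thickening, since the norm is a positive integer.

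\begin{prop}\label{prop:acc}
There is no infinite sequence of minimal solid tori representing $K$ whose slopes strictly increase.
\end{prop}

\subsubsection*{Proof of Theorem~\ref{thm:attained}}
By Proposition~\ref{prop:acc}, every nonempty family of minimal solid tori has a member of largest slope. Thickening never decreases the slope. So among the minimal thickenings of a given solid torus, one of largest slope is non-thickenable. In the same way, a minimal solid torus of largest slope has slope $w(K)$. A non-thickenable torus has the same slope as its minimal thickenings, which gives the assertion about increasing sequences. Finally, a solid torus of slope $\tbb(K)+1$ would contain a Legendrian core with $tb=\tbb(K)+1$. \qed

\subsubsection*{Proof of Proposition~\ref{prop:acc}}
Suppose that there is such a sequence. We will construct a compressing disk for the exterior of $K$. We may assume that no slope in the sequence is that of a $g_i$. We write $O(1)$ for quantities that are bounded along the sequence.

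We fix signs with the model $\ker(\cos z\,dx-\sin z\,dy)$. The dividing set on a tube about the $z$-axis is a left-handed double helix. Look at the tube from outside, and call the distance between consecutive dividing points on a vertical line a \emph{step}. Then the following hold.
\begin{enumerate}
\item[(M1)] A dividing curve that travels once around the tube, in either direction, comes back two steps to its right.
\item[(M2)] If the tube is a square prism, each rounded corner moves the dividing curve half a step to its right. This is the edge-rounding lemma.
\item[(M3)] A bypass attached from outside along a vertical arc removes one turn from the helix. One attached from inside creates a closed dividing curve.
\end{enumerate}

\smallskip\noindent\emph{Step 1: Normal position.}
Let $N$ be a term of the sequence. After an isotopy of the contact structure, $N=N_0$ and $F$ is convex, with a dividing set $\Gamma$ of the following form.
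\begin{itemize}
\item On $T_0$ it comes from a family of parallel closed geodesics, exactly one of which meets the puncture, passing through the origin.
\item On $F_*$ it is a fixed system of arcs that does not depend on $N$.
\item On each $A_j$ it consists of two spanning arcs that spiral as in (M1), and that meet each edge efficiently and at least three times.
\end{itemize}
To arrange this, take a Darboux ball at the vertex, make the arcs of $G$ Legendrian with ends on the dividing sets, and stabilize them. Among all such positions for $N$, choose one that minimizes $|\Gamma\cap C|$.

Legendrian realize $C$, make the $D_i$ convex, cut along them and round corners. Since $B$ is tight, its dividing set $\Gamma_B$ is connected. Let $x(e)=|\Gamma\cap e|$ for each edge $e$. After passing to a subsequence, each $x(e)$ is constant or tends to infinity. In the second case we call $e$ \emph{long}, and we may assume that $x(e)$ is large throughout.

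There is no bypass in $H$ attached along a subarc of a long edge, or of a parallel copy of one. For an edge in $T_0$, such a bypass would thicken $N$, lowering one term of $\|N\|$ and raising neither of the others. For an edge in $A_j$, it would lower $|\Gamma\cap C|$ by (M3).

It follows that no dividing arc in a face has both ends on the same long side of that face. For faces in $F$ this holds by construction. For $D_i$, an outermost such arc would give a bypass. So all but $O(1)$ dividing arcs in a face join two different long sides. The arcs that join a given pair of sides are parallel and consecutive. We call such a family a \emph{band} $b$, and write $x(b)$ for its number of arcs.

\smallskip\noindent\emph{Step 2: First returns.}
Each long edge has two copies in $\partial B$, which we call \emph{ridges}. We view $\partial B$ from outside $B$. Fix a ridge, pushed slightly into $F$, and a direction of crossing it. Number its points on $\Gamma_B$ as $p_1,p_2,\dots$ from left to right.

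A circle in a sphere and an arc crossing it three times can be in one of two configurations, which are mirror images. By (M3), the bypass attached from inside disconnects the circle in the configuration of the helix, and is trivial in the other one. Trivial bypasses exist, so Step 1 shows that every triple $p_i,p_{i+1},p_{i+2}$ is as in the helix. That is, if we leave $p_i$ along $\Gamma_B$ in the chosen direction, we reach $p_{i+2}$ before $p_{i+1}$.

The circle $\Gamma_B$, once oriented, crosses the ridge in alternating directions. By induction the points therefore occur on it in the cyclic order
\[
p_1,\ p_3,\ p_5,\ \dots,\ p_6,\ p_4,\ p_2 .
\]
So the arc $\beta_i$ of $\Gamma_B$ that leaves $p_i$ in the chosen direction first returns to the ridge at $p_{i+2}$, whenever that point exists. The arcs $\beta_i$ have disjoint interiors.

\smallskip\noindent\emph{Step 3: Spirals.}
The arcs $\beta_i$ and $\beta_{i+1}$ run side by side until they reach two adjacent points on a ridge that do not enter the same band. There are $O(1)$ such pairs of points, and each affects $O(1)$ indices $i$. So the $\beta_i$ fall into $O(1)$ \emph{runs}, each consisting of consecutive arcs that pass side by side through the same bands.

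A run of at least three arcs crosses no ridge twice. Indeed, three adjacent arcs cross any other ridge at consecutive points, and by Step 2 the leftmost could return to it only at a point of the rightmost. Thus the run spirals around an annulus, whose core $c$ is a simple closed curve passing through bands and crossing each ridge at most once. There are only finitely many possibilities for $c$.

Call a point on a ridge \emph{good of type $c$} if it belongs to such a run and is at least ten steps from both of its ends. All but $O(1)$ points are good. The arcs of $\Gamma_B$ near a good point of type $c$ follow $c$ for a full turn in both directions. This has two consequences.

First, the number of good points of type $c$ is the same, up to $O(1)$, on all the ridges that $c$ crosses. Let $t_c$ be this number on one of them. Then every band $b$ in $\partial B$ satisfies
\begin{equation}\label{eq:weights}
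x(b)=\sum_{c\ \text{through}\ b}t_c+O(1).
\end{equation}
Second, draw each $c$ along the arc $\beta_i$ of a good point, closing it up along the ridge. Curves of different types are then disjoint. For if two of them met, a nearby first-return arc of $\Gamma_B$ would follow both.

\smallskip\noindent\emph{Step 4: A surface.}
Pass to a subsequence with the following properties. The set of bands, the set of types and the signs of the $\det(g_i,\gamma(N))$ are constant. The numbers $x(e)$, $x(b)$ and $t_c$ are nondecreasing. The errors in \eqref{eq:weights} are constant, and so is the number of points on each long side of each face that lie on no band.

Let $N$ and $N'$ be two terms, with classes $\gamma=(p,ps)$ and $\gamma'=(p',p's')$, where $s<s'$. We mark the data of $N'$ with primes. For each band $b$, draw $x'(b)-x(b)$ parallel arcs in its face. Each of the three faces along an edge $e$ has $x'(e)-x(e)$ endpoints on $e$, so the arcs fit together. They form the following curves.
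\begin{itemize}
\item In $\partial B$ they form $t'_c-t_c$ copies of each $c$, by \eqref{eq:weights} and the disjointness of the types. Cap these with disjoint disks in $B$.
\item In $A_j$ they form copies of the core circle. Cap these with meridian disks of $\nu(G)$.
\item In $T_0$ they meet each edge along $g_i$ in $|\det(g_i,\gamma'-\gamma)|$ points. The faces of $T_0$ are truncated triangles and strips, so these numbers determine the curves. They are parallel essential curves of total class $\gamma'-\gamma$, and they cross the edges in the same direction as $\gamma$ does.
\end{itemize}
We obtain a properly embedded surface $\Sigma$ in the exterior of $K$, whose boundary is the third family.

\smallskip\noindent\emph{Step 5: Its Euler characteristic.}
We compute in the contact structure belonging to $N$. Give the points of $\Gamma$ on each long edge consecutive integer coordinates, so that the dividing set of the adjacent disk meets the edge at half-integers.

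Travel through a band, seen from a chosen side of its face. Change the signs of the coordinates on its two edges, if necessary, so that both increase to the right. The band then matches points by a translation $t\mapsto t+\delta$. The number $\delta$ is unchanged if we travel in the opposite direction, and it changes sign if we look from the other side.

For a closed curve $c$ in $F$ or $\partial B$ that passes through bands, let $h(c)$ be the sum of the numbers $\delta$ along it. Here $F$ is seen from outside $Z$, and $\partial B$ from outside $B$. We evaluate $h$ on the three families.
\begin{itemize}
\item Suppose that $c\subset\partial B$ crosses $\ell$ ridges. A dividing curve that follows $c$ moves $h(c)$ steps to the right in the bands, and $\ell/2$ steps at the corners by (M2). It returns two steps to the right by Step 2. So $h(c)=2-\ell/2$.
\item If $c\subset A_j$, then $h(c)=2$ by (M1).
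\item Let $c\subset T_0$ be oriented as in Step 4. In the universal cover of $\partial N_0$, the bands preserve each lifted dividing curve. So $h(c)$ is a signed count of the lifts that $c$ crosses, and $h(c)=-\det(\gamma,c)$. The sign can be read from (M1), where $\gamma=(2,-2k)$, $c=(0,-1)$ and $h(c)=2$.
\end{itemize}

Let $\Sigma_0$ be a component of $\Sigma$, containing $f$ of the capping disks and meeting $C$ in $v$ points. Each arc of $\Sigma_0$ in a face is seen exactly once from each side. So the sum of $h$ over all its curves in $F$ and $\partial B$ is zero. Its curves in $\partial B$ cross ridges $2v$ times in total, and therefore
\[
2f-v-\det(\gamma,\partial\Sigma_0)=0 .
\]
The surface $\Sigma_0$ has $v$ vertices, $3v/2$ edges and $f$ two-cells, so this says that $2\chi(\Sigma_0)=\det(\gamma,\partial\Sigma_0)$. Summing over the components gives
\[
2\chi(\Sigma)=\det(\gamma,\gamma'-\gamma)=pp'(s'-s)>0 .
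\]
So some component has positive Euler characteristic, and by the same formula it has nonempty boundary. It is a disk with essential boundary on $\partial N_0$. This contradicts the nontriviality of $K$. \qed

\section{Building Knots of Prescribed Width}

In this section we prove Theorem~\ref{thm:realize}. Let $K\cup J$ be a link with $J$ unknotted, and let $K_0$ be a knot. Identify the exterior of $J$ with a tubular neighborhood of $K_0$, matching the longitudes, and write $K(J,K_0)$ for the image of $K$. This identification preserves the Seifert framing of $K$, and hence preserves slopes. If $K_0$ is slice, then $K(J,K_0)$ is concordant to $K$.

By a \emph{companion} we mean a nontrivial slice knot $K_0$ with $w(K_0)\ge-1/3$. The integer $d(K_0)\ge3$ is finite by Theorem~\ref{thm:attained}. For each $n\ge2$, Yasui constructs a nontrivial ribbon knot whose $(n,-1)$-cable has $\tbb=-1$ \cite[Proposition 4.2]{Y}. Such a knot has $d\ge2n-1$ by Theorem~\ref{thm:main}. So there are companions with $d(K_0)$ as large as we like.

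A \emph{realization} of $K\cup J$ is a solid torus $N\subset(S^3,\xi_{std})$ together with a disjoint Legendrian knot, also denoted $J$, such that the core of $N$ and $J$ form the given smooth link. Its slope is the slope of $N$.

\begin{lem}\label{lem:transfer}
Let $K_0$ be a companion, $d=d(K_0)$ and $K^*=K(J,K_0)$.
\begin{enumerate}
\item If $(N,J)$ is a realization with $tb(J)\ge-d$, then $N$ is contactomorphic to a solid torus of the same slope representing $K^*$. Legendrian knots in $N$ that bound Lagrangian disks are sent to knots that bound Lagrangian disks.
\item If $K^*$ is represented by a solid torus of slope $s$, then $K\cup J$ has a realization of slope $s$ with $tb(J)=-d-1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Stabilize $J$ until $tb(J)=-d$. The complement $U$ of a small standard neighborhood of $J$ contains $N$ and has slope $-1/d$. Take a solid torus $V$ representing $K_0$ with two dividing curves of slope $-1/d$, and let $X$ be its exterior. By Proposition~\ref{prop:signs}, $X\cup U$ is the standard sphere. This proves the first assertion.

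By the same proposition we may assume that the first two signs of $V$ differ. Then $V$ contains a concentric solid torus $V'$ of slope $-1/2$ with mixed boundary. Both $Y(V)$ and $Y(V')$ are contact $(+1)$-surgery on a core of $V'$. So $Y(V)$ has an exact filling $W$, by Proposition~\ref{prop:mixed}.

Attach a round symplectic $1$-handle \cite{A,CM} to $B^4\sqcup W$ along $J$ and the Legendrian core of $S\subset Y(V)$. The result is an exact filling of $X\cup U$. A Lagrangian disk in $B^4$ with boundary in $N$ survives in this filling. An exact filling of the standard sphere has standard completion \cite{Gr}, so the second assertion follows, as in \cite{CET}.

(2) The given solid torus lies, as the pattern, in a solid torus $V$ representing $K_0$. The slope $s_0$ of $V$ is less than $-1/(d+1)$. It suffices to embed $V$ concentrically, preserving slopes, in a tight solid torus with two dividing curves of slope $-1/(d+1)$. Indeed, the latter is the complement of an unknot with $tb=-d-1$. By Lemma~\ref{lem:two} we may assume that $V$ has two dividing curves.

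Consider the sequence $\dots,-3,-2,-1,-\frac12,-\frac13,\dots$. Suppose that $s_0$ lies strictly between consecutive terms $a$ and $b$. The path of $V$ passes through $a$, and by Proposition~\ref{prop:mixed} all its signs after $a$ agree. So this part of $V$ embeds in the basic slice of that sign from $a$ to $b$. We may therefore assume that $s_0$ is a term of the sequence. Now add basic slices along the sequence until the slope is $-1/(d+1)$. Up to slope $-1$ we obtain standard neighborhoods, and from then on the path is a shortest one. So the result is tight.
\end{proof}

\begin{lem}\label{lem:imbalance}
Let $(N,J)$ be a realization in which $J$ is a curve of slope $r$ on a larger torus concentric with $N$, and has twisting $-t<0$ relative to this torus. Then $N$ has a thickening whose slope $s$ satisfies $s\cdot r\le t$.
\end{lem}

\begin{proof}
Among the thickenings of $N$ in the complement of $J$, choose one whose dividing set has least intersection number with the slope $r$. Suppose that this number exceeds $2t$. Then a convex annulus from $J$ to a ruling curve of slope $r$ contains a bypass along the ruling curve, by the imbalance principle. Attaching it lowers the intersection number.
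\end{proof}

The main ingredient is an unknot $J$ that can be Legendrian at a bounded cost outside a solid torus of slope less than $\sigma$, but not outside one of a given slope greater than $\sigma$. Let
\[
V=\{(\zeta,\phi)\in\mathbb C\times\R/\Z:|\zeta|\le3\},\qquad N_1=\{|\zeta|\le1\},
\]
with the product framing. Fix an irrational number $\sigma$ and a toric contact structure on $V$ for which the torus $|\zeta|=2$ has slope $\sigma$.

Let $M_1$ be a Legendrian approximation of the meridian $\{|\zeta|=3/2,\ \phi=0\}$. Rotate it so that a point farthest from the core has $\arg\zeta=0$ and $\phi=0$. For an integer $p\ge1$, let $a$ be the Legendrian arc that runs radially from this point to $|\zeta|=2$, follows the leaf
\[
\phi\mapsto(2e^{2\pi i\sigma\phi},\phi),\qquad 0\le\phi\le p+\tfrac12,
\]
and returns radially to the correspondingly rotated copy $M_2$ of $M_1$. We smooth its two corners. It is embedded because $\sigma$ is irrational.

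Let $J_p$ be the Legendrian band sum of $M_1$ and $M_2$ along $a$. In a front chart around $a$, this replaces two facing cusps by two horizontal strands. The knot $J_p$ bounds a disk in $V$ that meets $N_1$ in the meridian disks at $\phi=0$ and $\phi=1/2$. If necessary, add one crossing between the strands near $M_1$, so that these two intersections have opposite signs. In either case
\begin{equation}\label{eq:tbJ}
tb(J_p)\ge2\,tb(M_1)\qquad\text{for all }p .
\end{equation}

Let $P$ be the part of the disk outside $N_1$. It is a pair of pants bounded by $J_p$ and two meridians $m_1,m_2\subset\partial N_1$. Extend $a$ radially to an arc in $P$ from $m_1$ to $m_2$. Along the leaf, the band and the torus are both transverse to the contact planes. So we may take $P$ tangent to the torus there, with twisting near the ends of $a$ that is bounded independently of $p$. We now regard $J_p$, $P$ and $a$ as smooth objects.

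\begin{prop}\label{prop:spiral}
Fix a rational number $s'>\sigma$ and an integer $n\ge1$. If $p$ is large enough, there is no universally tight contact structure on $V$ for which $\partial N_1$ is convex with two dividing curves of slope $s'$ and $J_p$ is Legendrian with $tb=-n$.
\end{prop}

We postpone the proof and first deduce the theorem.

\subsubsection*{Proof of Theorem~\ref{thm:realize}}
The unknot has width $0$. We treat the remaining cases in three steps.

\smallskip\noindent\emph{Step 1: Lagrangian slice knots of width $-1/k$.}
Let $k\ge1$. Choose a companion $K_0$ with $d=d(K_0)>k^2$, and an integer $j$ with
\[
j(k-1)<d<jk .
\]
Let $K$ be the unknot, and let $J$ be a curve of slope $j$ on a torus around it. Take a universally tight solid torus $N$ representing $K$ with two dividing curves of slope $-1/k$. A ruling curve on a parallel torus just outside $N$ realizes $J$ with $tb=j-(jk+1)\ge-d$.

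By Lemma~\ref{lem:transfer}(1), the knot $Q_k=K(J,K_0)$ is represented by a universally tight solid torus $U_k$ of slope $-1/k$. Every Legendrian core of $U_k$ with $tb=-1$ bounds a Lagrangian disk, since this is true in $N$.

Conversely, suppose that a solid torus of slope $s$ represents $Q_k$. By Lemmas~\ref{lem:transfer}(2) and~\ref{lem:imbalance}, some solid torus representing the unknot has slope $-a/b\ge s$, where $a,b\ge1$ and
\[
a+jb\le j+d+1\le j+jk .
\]
So $b\le k$ and $s\le-1/k$. Hence $w(Q_k)=-1/k$.

\smallskip\noindent\emph{Step 2: Approximating a given width.}
Let $s<\sigma<s'$, with $s$ and $s'$ rational and $\sigma$ irrational. We choose a base knot $K$ in one of two ways.
\begin{enumerate}
\item[(i)] $K$ is a nontrivial positive torus knot with $\tbb(K)>s'$.
\item[(ii)] $-1/(k-1)<s<s'<-1/k$ for some $k\ge2$, and $K=Q_k$.
\end{enumerate}
In both cases $K$ is represented by a toric solid torus $V$ as above, in which the foliation of $\partial N_1$ has slope between $s$ and $\sigma$. In case (i) we find it in a standard neighborhood, and in case (ii) in $U_k$. Let $N\subset N_1$ be a concentric solid torus with two dividing curves of slope $s$.

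Choose a companion $K_0$ with $d=d(K_0)\ge-2\,tb(M_1)$. Then choose $p$ as in Proposition~\ref{prop:spiral} for $n=d+1$, and set $K'=K(J_p,K_0)$. By \eqref{eq:tbJ} and Lemma~\ref{lem:transfer}(1), $K'$ is represented by a copy of $N$.

We claim that no solid torus representing $K'$ has slope at least $s'$. Otherwise Lemma~\ref{lem:transfer}(2) gives a realization of $K\cup J_p$ with two dividing curves of slope $s'$ and $tb(J_p)=-d-1$. Equivalently, there is a contact structure on $S^3$, isotopic to $\xi_{std}$, for which $(N_1,J_p)$ is such a realization. We may assume that $\partial V$ is convex.

In case (i), $V$ is universally tight by Theorem~\ref{thm:ELT}(2). This contradicts Proposition~\ref{prop:spiral}.

In case (ii), the slope of $V$ is at most $w(Q_k)=-1/k$. Embed $V$ in $V^+$ as in Lemma~\ref{lem:two}. Let $N_2$ be a concentric solid torus in the interior of $N_1$ with two dividing curves of slope $-1/(k-1)$. Since $V^+$ is contactomorphic to a solid torus in $S^3$, Proposition~\ref{prop:mixed} shows that all the signs in $V^+\setminus N_2$ agree. Replace the structure on $N_2$ by the one all of whose signs agree with these. This makes $V$ universally tight and changes nothing near $\partial N_1$ or outside it. So Proposition~\ref{prop:spiral} is again contradicted, and the claim follows.

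\smallskip\noindent\emph{Step 3: Exact values.}
Let $s=a/b$ in lowest terms, with $b\ge1$. In the Lagrangian slice case we may assume, by Step 1, that $s\in(-1,0)$ is not of the form $-1/k$. Choose a companion $K_1$ with $d_1=d(K_1)\ge b$. Choose $s'>s$ so close to $s$ that no fraction with denominator at most $d_1+1$ lies in $(s,s')$. In the Lagrangian slice case also arrange that (ii) holds.

Let $K'$ be the knot from Step 2, and let $J$ be its meridian, so that $K'(J,K_1)=K'\#K_1$. A meridional ruling curve just outside the copy of $N$ realizes $J$ with $tb=-b\ge-d_1$. So $w(K'\#K_1)\ge s$ by Lemma~\ref{lem:transfer}(1).

Conversely, suppose that a solid torus of slope $s''$ represents $K'\#K_1$. By Lemmas~\ref{lem:transfer}(2) and~\ref{lem:imbalance}, some solid torus representing $K'$ has slope at least $s''$, with denominator at most $d_1+1$. This slope is less than $s'$ by Step 2, and so it is at most $s$. Hence $w(K'\#K_1)=s$.

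In case (i), the knot $K'\#K_1$ is concordant to a nontrivial torus knot, so it is not slice. In case (ii), $N\subset U_k$ contains a Legendrian core with $tb=-1$, and this core bounds a Lagrangian disk by Step 1. Two applications of Lemma~\ref{lem:transfer}(1) show that $K'\#K_1$ is Lagrangian slice. \qed

\subsubsection*{Proof of Proposition~\ref{prop:spiral}}
Suppose that such a contact structure exists. All covers of $V$ are then tight. We write $O(1)$ for quantities bounded independently of $p$ and of the contact structure. Let $v$ be the denominator of $s'$.

After an isotopy of the contact structure, $m_1$ and $m_2$ are Legendrian ruling curves and $P$ is convex. There is no closed dividing curve on $P$. Indeed, a parallel curve would bound a disk in $V$ and could be Legendrian realized with $tb=0$. So the dividing set of $P$ consists of $n+2v$ arcs, and some embedded arc from $m_1$ to $m_2$ crosses it at most $n+2v$ times.

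In a pair of pants, this arc is isotopic to $a$ if its endpoints may slide along $m_1$ and $m_2$. The isotopy extends to an isotopy of $V$ that preserves $N_1$, $P$ and $J_p$. So we may assume that $a$ itself crosses the dividing set $O(1)$ times.

The meridians cut $\partial N_1$ into annuli $E_1=\{0\le\phi\le\frac12\}$ and $E_2=\{\frac12\le\phi\le1\}$, each crossed by $2v$ dividing arcs. Let $x_i$ be the angle, measured in full turns, through which one of these arcs turns about the core as it crosses $E_i$. The numbers $x_i$ need not be bounded, but
\begin{equation}\label{eq:sum}
x_1+x_2=s'+O(1).
\end{equation}
We bound each of them from above by working in a cover.

\smallskip\noindent\emph{A bound for $x_1$.}
In the universal cover of $V$, take the lift of $P$ with boundary meridians at $\phi=0$ and $\phi=p+\frac12$. Join it to the part of the lift of $\partial N_1$ between these meridians, and round corners. The resulting convex surface is orientable, by our choice of signs.

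Close up the lift of $a$ by an arc on the tube that runs parallel to a dividing arc, except near its ends. This arc turns $s'p+x_1+O(1)$ times about the core. We obtain a nonseparating curve $c_1$ that meets the dividing set $O(1)$ times. Legendrian realize it, so that its twisting relative to the surface is $O(1)$.

Now apply the diffeomorphism $(\zeta,\phi)\mapsto(e^{-2\pi i\sigma\phi}\zeta,\phi)$. The lift of $a$ becomes three sides of a rectangle, and the surface twists boundedly along it. The other arc of $c_1$ now turns
\[
\omega=(s'-\sigma)p+x_1+O(1)
\]
times around the tube. Shrinking that arc to the core shows that $c_1$ is an unknot with surface framing $\omega+O(1)$. So $tb(c_1)=\omega+O(1)$, and the Bennequin inequality gives
\begin{equation}\label{eq:x1}
x_1\le-(s'-\sigma)p+O(1).
\end{equation}

\smallskip\noindent\emph{A bound for $x_2$.}
In the same way, round the corners of $P\cup E_2$ and close up $a$ by an arc that follows a dividing arc across $E_2$. This gives a Legendrian curve $c_2\subset V$, with winding number $p+1$ and twisting $O(1)$ relative to the surface.

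Pass to the $(p+1)$-fold cover of $V$. After a small smooth isotopy that tilts the radial segments, two consecutive lifts of $c_2$ are graphs of functions $\zeta(\phi)$ and $\zeta(\phi+1)$. The straight segments between them sweep out an embedded annulus.

For every $\phi$, one of the two points lies on the leaf at radius $2$, and the other has radius at most $2$. So the segment stays within a right angle of the inward radial direction at the first point. The role of first point needs to change only twice. Hence the annulus framing of each lift turns $\sigma p+O(1)$ times relative to the product framing.

The surface framing turns $\sigma p+O(1)$ times along $a$ and $x_2+O(1)$ times along $E_2$. So each of the two lifts has contact twisting $x_2+O(1)$ relative to the annulus. The Bennequin inequality for the annulus gives
\begin{equation}\label{eq:x2}
x_2\le O(1).
\end{equation}

Adding \eqref{eq:x1} and \eqref{eq:x2}, and using \eqref{eq:sum}, we find that $(s'-\sigma)p\le O(1)$. This is false for large $p$. \qed

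\end{document}
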